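\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\Fh}{\mathcal{F}}
\newcommand{\Vh}{\mathcal{V}}
\newcommand{\Mh}{\mathcal{M}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Xe}{X_{\mathrm{el}}}
\newcounter{nr}[section]
\renewcommand{\thenr}{\arabic{section}.\arabic{nr}}
\newcommand{\bn}{\par\medskip\noindent\refstepcounter{nr}{\bf\thenr}\ }
\newenvironment{stmt}[1]{{\bf #1:}\ \it}{\par\smallskip}
\newenvironment{proof}{\par\noindent{\bf Proof:}\ }{\mbox{}\hfill$\Box$\par}
\newcommand{\step}[1]{\par\smallskip\noindent{\it #1}\ }

\begin{document}

\title{\Large\sc The Nuclear Dimension of\\ Continuous Fields of Simple $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

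\begin{abstract}
We determine the nuclear dimension of every separable $C^*$-algebra with Hausdorff primitive ideal space. If it is finite and the algebra is not $AF$, it is the larger of one and the covering dimension of the set of points with elementary fibre.

We also show that the nuclear dimension of an extension is the maximum of the values for the ideal and the quotient, provided the quotient has a composition series of continuous fields of simple quasidiagonal $C^*$-algebras. The ideal may be any separable $C^*$-algebra.

For the algebras so obtained, nuclear dimension is subadditive under tensor products, and finite values greater than one always come from commutative subquotients.
\end{abstract}

\section{\large\sc Introduction}

Winter proposed in \cite{Wi1} to measure the size of a nuclear $C^*$-algebra by treating its completely positive approximations like open coverings. His completely positive rank grew into the decomposition rank \cite{KW} and the nuclear dimension \cite{WZ2}. The latter is at most $n$ if the identity map is approximately a sum of $n+1$ ``colours'', each of which returns from a finite-dimensional algebra by an order zero map.

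The value of this invariant is understood at two opposite ends. For commutative and subhomogeneous algebras it is the dimension of the spaces of irreducible representations \cite{Wi1,Wi2,WZ2}. For simple algebras it is $0$, $1$ or $\infty$ \cite{Wi3,CETWW,CE}. After the results of \cite{TiW,BGSW} on nonsimple algebras, this trichotomy was recently established for all separable algebras without elementary subquotients \cite{OAI}.

Between the two ends one expects that only commutative pieces contribute. Let $\delta(A)$ be the supremum of $\dim Y$, taken over all $C_0(Y)$ which occur as a hereditary subalgebra of a quotient of $A$. The expected formula, for separable $A$ of finite nuclear dimension and not $AF$, is
\[
\dn A=\max(1,\delta(A)). \tag{$*$}
\]
Its case $\delta(A)\le 1$ is Problem LXXXI of \cite{STW}. Problem LXXXII asks whether
\[
\dn E=\max(\dn I,\ \dn E/I) \tag{$**$}
\]
for every ideal $I$ of a $C^*$-algebra $E$. The first open question in \cite{Wi1}, posed there for the completely positive rank, is whether dimension is subadditive under tensor products.

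The general estimates are far from these formulas. For extensions one has the bound $\dn I+\dn E/I+1$, and for tensor products a multiplicative one \cite{WZ2}. The estimates for continuous fields are multiplicative as well, and involve the dimension of the whole base space (cf.\ \cite{Ca}). Formula $(**)$ was verified for the Toeplitz algebra by Brake and Winter \cite{BW}, and then for further classes of extensions, e.g.\ in \cite{GT,Ev}. Evington, Faurot and Schafhauser \cite{EFS} treat full extensions with stable ideal. Under a faithfulness condition on the approximations of the quotient they obtain the bound $\max(\dn I+1,\dn E/I)$, and they remove the summand $1$ if $I$ is a stable Kirchberg algebra.

In this paper we prove $(*)$ for every separable $C^*$-algebra with Hausdorff primitive ideal space, that is, for every continuous field of simple $C^*$-algebras. We also say exactly when the nuclear dimension of such a field is finite (Theorem \ref{thmA}). The base space may be infinite-dimensional, and elementary and nonelementary fibres may both be dense. Next we prove $(**)$ whenever $E/I$ has a composition series of continuous fields of simple quasidiagonal $C^*$-algebras (Theorem \ref{thmB}). Apart from separability, nothing is assumed about the ideal or about the way it sits in $E$. As a consequence we get $(*)$ for algebras with such composition series, and the additive product formula for both classes.

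The proof imitates the classical argument that covering dimension is bounded by inductive dimension. The elementary fibres lie over an open set on which $n+1$ colours are enough, and over the complement the algebra is $\Zh$-stable and needs only two colours. These two colourings cannot be joined directly. We therefore separate them by a closed set $H$ on which the elementary locus has smaller dimension. By induction the cylinder over $H$ has a colouring which is much finer than both of them. It is joined to the first one by means of Lin's theorem on almost commuting matrices. To join it to the second one we cut every colour along a region of very small trace, and then close the cut by a unitary conjugation.

Some of the ingredients have well-known relatives. The joining lemma \ref{merge} is a noncommutative form of the saturated union of \cite{BD}, and the reuse of colours across an extension goes back to \cite{BW}. That a colour with full spectrum can absorb a defect is the principle behind \cite{Ev,EFS}, where it rests on classification theorems; our version \ref{absorb} is an elementary shift of eigenvalues. Lemma \ref{strand} is a local quantization in the spirit of \cite{Po}. The main theorems of \cite{OAI} are used as a black box.

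We do not settle $(*)$ and $(**)$ for all $C^*$-algebras. The cases left open are described at the end.

Sections 1 and 2 collect what we need from $C^*$-algebra theory and from dimension theory. Section 3 introduces colours and the three lemmas just mentioned. The induction is carried out in Section 4, and the theorems are deduced in Section 5. Section 6 contains some questions.

\section{\large\sc $C^*$-algebra preliminaries}

We write $M^+$ for the unitization and $\Mh(M)$ for the multiplier algebra of $M$, and $\her(a)=\overline{aMa}$. Standard facts on completely positive contractive (c.p.c.) maps, nuclearity and quasidiagonality can be found in \cite{BO}.

\bn\label{oz}
A completely positive map $\varphi:F\to M$ has order zero if it preserves orthogonality. Then $\varphi=h\pi(\,\cdot\,)$ for a $*$-homomorphism $\pi:F\to M^{**}$, the supporting homomorphism, and a positive $h$ commuting with $\pi(F)$ \cite{WZ1}. If $F$ is unital, $h=\varphi(1)$. For contractive $\varphi$ and $f\in C_0((0,1])_+$, the map $f(\varphi)=f(h)\pi(\,\cdot\,)$ is an order zero map into $M$.

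Let $F$ be finite-dimensional. Then c.p.c.\ order zero maps on $F$ lift along quotient maps \cite{Lo}. If we discard the summands of $F$ on which $\varphi$ vanishes and rescale $\varphi$ on each of the others, we obtain an isometric order zero map with the same range.

\bn\label{almost}
\begin{stmt}{Lemma}
For $\varepsilon>0$ there is $\eta>0$ such that the following holds. If $\varphi_1,\varphi_2$ are c.p.c.\ order zero maps from finite-dimensional algebras into a $C^*$-algebra $M$ and $\|\varphi_1(1)\varphi_2(1)\|\le\eta$, then there are c.p.c.\ order zero maps $\varphi_i'$ with orthogonal ranges and $\|\varphi_i'-\varphi_i\|\le\varepsilon$.
\end{stmt}
\begin{proof}
Set $\gamma=\varepsilon/2$, $h_i=\varphi_i(1)$, $a=(h_1-\gamma)_+$ and $b=(1-h_2/\gamma)_+\in M^+$. Then $b$ is orthogonal to the range of $\varphi_2':=(\varphi_2-\gamma)_+$. The support projection $e$ of $a$ satisfies $\|(1-b)e\|\le\eta/\gamma^2$, so $a^2/4\le ab^2a\le a^2$ if $\eta$ is small. Hence, if $ba=w|ba|$ is the polar decomposition, $x\mapsto wxw^*$ is an isomorphism of $\her(a)$ onto $\her(ba^2b)$. Moreover
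\[
\|wa-a\|\le\|a-|ba|\|+\|ba-a\|,
\]
which tends to zero with $\eta$, uniformly in all the data. So $\varphi_1':=w(\varphi_1-\gamma)_+(\,\cdot\,)w^*$ will do.
\end{proof}

\bn\label{perm}
By definition \cite{WZ2}, $\dn A\le n$ if $\id_A$ is a point-norm limit of maps $\sum_{i=0}^n\varphi_i\psi_i$, where $\psi_i:A\to F_i$ is c.p.c., $F_i$ is finite-dimensional and $\varphi_i:F_i\to A$ is c.p.c.\ of order zero.

Nuclear dimension does not increase when passing to quotients or hereditary subalgebras. Upper bounds pass to inductive limits, and
\[
\dn(A\otimes B)+1\le(\dn A+1)(\dn B+1).
\]
In the separable case, $\dn C_0(Y)=\dim Y$, and the value is zero exactly for $AF$ algebras. See \cite{WZ2}, Section 2.

\bn\label{oai}
Let $\Zh$ be the Jiang--Su algebra. A $C^*$-algebra is elementary if it is isomorphic to the compact operators on a nonzero Hilbert space.

\smallskip\noindent
\begin{stmt}{Theorem}
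{\rm(\cite{OAI}, Section 1)} Let $A$ be separable and nuclear. Then $\dn(A\otimes\Zh)\le1$. If $\dn A<\infty$ and no quotient of an ideal of $A$ is elementary, then $A\cong A\otimes\Zh$.
\end{stmt}

\bn\label{Z}
We use $\Zh\cong\Zh\otimes\Zh$ and the following facts. Here $\mathrm d(a)$ denotes the trace of the support of $a\in\Zh_+$.

(i) There is a positive contraction in $\Zh$ whose spectral distribution is Lebesgue measure on $[0,1]$ (\cite{Ro}, Theorem 2.1).

(ii) Let $a,b\in C([0,1],\Zh)$ be positive contractions and $\nu\in\mathbb N$, with $\nu\,\mathrm d(a(\tau))<\mathrm d(b(\tau))$ for all $\tau$. Then $a\otimes1_\nu$ is Cuntz below $b$, because $\Zh$ has strict comparison \cite{Ro} and Cuntz comparison in $C([0,1],\Zh)$ is pointwise (\cite{APS}, Theorem 2.1). Consequently there are $u_1,\dots,u_\nu\in\overline{b\,C([0,1],\Zh)}$ with $u_l^*u_{l'}=\delta_{ll'}(2a-1)_+$.

(iii) If $B$ is separable and $\Zh$-stable, there are $*$-homomorphisms $\beta:B\otimes\Zh\to B$ with $\beta(b\otimes1)$ arbitrarily close to $b$ for finitely many given $b$ (\cite{ToW}, Theorem 2.2).

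\bn\label{lin}
\begin{stmt}{Theorem}
{\rm(Lin \cite{Li})} For $\varepsilon>0$ there is $\eta>0$ such that any two self-adjoint contractions in a finite-dimensional $C^*$-algebra with commutator of norm at most $\eta$ are within $\varepsilon$ of two commuting self-adjoint elements of that algebra.
\end{stmt}

\bn\label{test}
Fix a free ultrafilter $\omega$ on $\mathbb N$, and let $M_\omega$ be the ultrapower of $M$. For a separable $C^*$-subalgebra $S\subset M_\omega$ we have Kirchberg's algebra
\[
F(S)=\big((M^+)_\omega\cap S'\big)\big/\{x\mid xS=Sx=0\}.
\]
For $c\in F(S)$ and $a\in S$, the product $ca\in M_\omega$ is well defined.

We shall often use the $\varepsilon$-test (\cite{Ki}, Lemma A.1). It concerns countably many conditions of the form $\lim_\omega f_j(x_j)=0$ on a sequence $(x_j)$, where the $x_j$ range over arbitrary nonempty sets and $f_j\ge0$. If any finite number of these conditions can be met with arbitrarily small error, then a single sequence meets all of them.

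\section{\large\sc Topological covering dimension}

\bn\label{top}
All spaces in this section are separable and metrizable, and $\dim\emptyset=-1$. Dimension is monotone on subspaces and subadditive on products of nonempty spaces, and it satisfies the sum theorem for countably many closed sets. A space of dimension at most $n$ is a union of $n+1$ subspaces of dimension at most zero. For this and for part (i) below, see \cite{En}, Sections 1.5 and 1.7.

\smallskip\noindent
\begin{stmt}{Proposition}
Let $Y$ be a subspace of $X$ with $\dim Y\le n$, where $n\ge0$.\\
(i) Given disjoint closed sets $C_+,C_-\subset X$, there are disjoint open sets $U_\pm\supset C_\pm$ such that $H=X\setminus(U_+\cup U_-)$ satisfies $\dim(H\cap Y)\le n-1$.\\
(ii) Given a family $\mathcal U$ of open subsets of $X$ covering $Y$, there are families $\Vh_0,\dots,\Vh_n$, each consisting of pairwise disjoint open subsets of $X$, which together cover $Y$ and refine $\mathcal U$.
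\end{stmt}
\begin{proof}
(i) is the separation theorem. For (ii), write $Y=Y_0\cup\dots\cup Y_n$ with $\dim Y_i\le0$. Partition $Y_i$ into relatively open sets $W$, each contained in some $U_W\in\mathcal U$. Let $\Vh_i$ consist of the sets $\{x\in U_W\mid \mathrm{dist}(x,W)<\mathrm{dist}(x,Y_i\setminus W)\}$.
\end{proof}

\bn\label{field}
Let $A$ be a separable $C^*$-algebra whose primitive ideal space $X$ is Hausdorff. Then $X$ is locally compact and metrizable, and $A$ is a $C_0(X)$-algebra with simple fibres $A_x$ and continuous norm functions $x\mapsto\|a_x\|$. For closed $Y\subset X$ let $A_Y$ be the corresponding quotient. We define the elementary locus by
\[
\Xe=\{x\in X\mid A_x\text{ is elementary}\}.
\]
In general it is neither open nor closed.

\smallskip\noindent
\begin{stmt}{Proposition}
(i) $\dim\Xe=\delta(A)\le\dn A$.\\
(ii) If $A$ is nuclear and $x$ lies in the closure of $\Xe$, then $A_x$ is quasidiagonal.
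\end{stmt}
\begin{proof}
(i) The inequality follows from \ref{perm}. A simple algebra with a nonzero commutative hereditary subalgebra is elementary. So the spectrum of a commutative hereditary subalgebra of a quotient of $A$ is a subspace of $\Xe$, and $\delta(A)\le\dim\Xe$.

Conversely, let $(b_j)$ be dense in $A_+$ and $a_j=(b_j-\frac12)_+$. The set $Y_j$ of points at which $\her(a_j)$ has commutative image is closed. The image of $\her(a_j)$ in $A_{Y_j}$ is $C_0(Y_j')$, where $Y_j'=\{x\in Y_j\mid (a_j)_x\ne0\}$. At each point of $\Xe$ some $a_j$ has rank one, so $\Xe=\bigcup Y_j'$. The $Y_j'$ are $\sigma$-compact of dimension at most $\delta(A)$, and the sum theorem applies.

(ii) Let $x_j\to x$ with $x_j\in\Xe$. A c.p.c.\ lift $A_x\to A$ yields asymptotically multiplicative and asymptotically isometric c.p.c.\ maps from $A_x$ into the quasidiagonal algebras $A_{x_j}$.
\end{proof}

\section{\large\sc Colours}

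Throughout this section $M$ is a $C^*$-algebra and $S\subset M_\omega$ is a separable $C^*$-subalgebra.

\bn\label{colour}
\begin{stmt}{Definition}
a) A cell is the range of a map $\varphi:\bF=\prod_\omega F_j\to M_\omega$ induced by isometric order zero maps $F_j\to M$, where the $F_j$ are finite-dimensional. A subset of $M_\omega$ is $\varepsilon$-monochrome if all of its elements are within $\varepsilon$ of one and the same cell.\\
b) A colour for $S$ is a positive contraction $c\in F(S)$ such that $cS$ is contained in a cell. An $n$-colouring of $S$ consists of colours $c_0,\dots,c_n$ with sum $1$.
\end{stmt}

\bn\label{rem}
{\bf Remarks:} (i) By \ref{oz}, the range of the map induced by any bounded sequence of order zero maps $F_j\to M$ lies in a cell. So does the range of an order zero map from a finite-dimensional algebra to $M_\omega$.

(ii) By the $\varepsilon$-test, a positive contraction $c\in F(S)$ is a colour if $c\Fh$ is $\varepsilon$-monochrome for all finite $\Fh\subset S$ and all $\varepsilon>0$. Likewise, $S$ has an $n$-colouring if there are sums of $n+1$ colours arbitrarily close to $1$.

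(iii) A unitary in the identity component of the unitary group of $F(S)$ lifts to a sequence of unitaries in $M^+$. Hence it conjugates colours to colours.

(iv) Let $cS\subset\varphi(\bF)$ as in the definition. All amplifications of $\varphi$ are injective and of order zero, so they reflect positivity and orthogonality. Therefore $\psi(a):=\varphi^{-1}(ca)$ defines a c.p.c.\ order zero map $S\to\bF$. Write $\psi=g\rho(\,\cdot\,)$ as in \ref{oz}. If $\pi_\varphi$ supports $\varphi$, then $\varphi(x\psi(a))b=\pi_\varphi(x)cab=\varphi(x\psi(ab))$. In other words,
\begin{equation}\label{module}
\varphi(x)\,b=\varphi(x\rho(b))\qquad\text{for } x\in\bF\psi(S),\ b\in S.
\end{equation}
Spectral projections in $\bF$ will always be taken coordinatewise, from a self-adjoint representing sequence.

\bn\label{basic}
\begin{stmt}{Proposition}
(i) If $J\subset M$ is a $C^*$-subalgebra with $\dn J\le n$ and $S\subset J_\omega$, then $S$ has an $n$-colouring.\\
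(ii) If $M$ is separable and nuclear and $M\subset M_\omega$ has an $n$-colouring, then $\dn M\le n$.\\
(iii) The sum of two orthogonal colours is a colour.
\end{stmt}
\begin{proof}
(i) Choose a positive contraction $r\in J_\omega$ acting as a unit on $S$. Approximating in each coordinate, we write the inclusion of $C^*(S,r)$ as a sum of completely positive maps $\alpha_0,\dots,\alpha_n$, each with range in a cell. Represent $M_\omega$ faithfully. By the Radon--Nikodym theorem (\cite{Ar}, Theorem 1.4.2), $\alpha_i(a)=T_ia$ for positive contractions $T_i$ commuting with $C^*(S,r)$. Thus $\alpha_i(r)a=\alpha_i(a)=a\alpha_i(r)$ for $a\in S$, and the $\alpha_i(r)$ form a colouring.

(ii) Lift the maps $\psi$ of \ref{rem}(iv) by the Choi--Effros theorem.

(iii) Let $c,c'$ be the colours, with maps $\varphi,\psi$ and $\varphi',\psi'$. Let $\Fh\subset S$ be a finite set of contractions and $\gamma>0$. Choose a positive contraction $r\in S$ which is a two-sided unit for $\Fh$ up to $\gamma$, and let $Q$ be the spectral projection of $\psi(r)$ for $[\gamma,\infty)$. As $\psi(ra)=\psi(r)\rho(a)$, we get $\|\psi(a)-Q\psi(a)Q\|\le4\gamma$ for $a\in\Fh$. Also $\varphi(Q)\le\gamma^{-1}cr$. With $Q'$ defined likewise, $\varphi(Q)\varphi'(Q')=0$. Now apply Lemma \ref{almost} coordinatewise to the two corners, and use \ref{rem}(ii).
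\end{proof}

\bn
In general a sum of colours is not a colour. The next definition describes a situation in which a colour can swallow the parts of a much finer one that it meets.

\smallskip\noindent
\begin{stmt}{Definition}
Let $\Fh$ be a finite set of contractions in a $C^*$-algebra $B$. An $\eta$-chart for $\Fh$ is a c.p.c.\ order zero map $\chi:G\to B$, with $G$ finite-dimensional, such that for each $a\in\Fh$ there is a contraction $a_G\in G$ with
\[
\|\chi(1)a-\chi(a_G)\|\le\eta\qquad\text{and}\qquad\|a\chi(1)-\chi(a_G)\|\le\eta .
\]
\end{stmt}

\bn\label{merge}
\begin{stmt}{Lemma}
For $\varepsilon>0$ there is $\eta>0$, depending on nothing else, such that the following holds. Let $v$ be a colour for $S$, $\Fh\subset S$ a finite set of contractions and $\chi:G\to S$ an $\eta$-chart for $\Fh$. Let $y\in S$ and $\zeta\in\Mh(S)$ be positive contractions such that
\[
\chi(1)y-y,\qquad [y,\chi(m)],\qquad[\zeta,\chi(m)],\qquad[\zeta,a]
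\]
have norm at most $\eta$ for all contractions $m\in G$ and all $a\in\Fh$. Then $\{ya+v\zeta a\mid a\in\Fh\}$ is $\varepsilon$-monochrome.
\end{stmt}
\begin{proof}
We split the finite-dimensional algebras belonging to $v$ into a corner lying inside the chart and a corner which is almost orthogonal to $y$.

Cutting down by an approximate unit, we may assume $\zeta\in S$. Fix a small $\gamma>0$. The symbols $\approx$ and $o(1)$ refer to errors which, for fixed $\gamma$, tend to zero with $\eta$, uniformly in all other data. Let $\varphi,\psi,g,\rho$ belong to $v$ as in \ref{rem}(iv), and let $h=\chi(1)$. Consider
\[
f(\tau)=(2\tau-1)_+,\qquad f_1(\tau)=\min(1,(4\tau-1)_+),\qquad f_0(\tau)=\min(1,4\tau),
\]
and put $\chi_0=f_0(\chi)$. We have $f_1f=f$ and $f_0f_1=f_1$. The chart condition gives
\begin{equation}\label{chart}
f_1(h)a\approx f_1(h)\chi_0(a_G)\approx af_1(h)\qquad(a\in\Fh).
\end{equation}
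Set $T=\psi(f(h))$ and $W=\psi(\zeta)$. Then $TW\approx WT$, and $W$ almost commutes with $\rho(a)$ and with $\rho(\chi_0(m))$.

Lift the order zero map $\psi\circ f(\chi):G\to\bF$ to order zero maps $G\to F_j$, and represent $T$ by their values at $1$. Their supporting homomorphisms induce a $*$-homomorphism $\pi:G\to\bF$ with $T\pi(m)=T\rho(\chi_0(m))$. Let $Q$ be the spectral projection of $T$ for $[\gamma/2,\infty)$. It commutes with $\pi(G)$, is dominated by $\pi(1)$ and lies in $\bF T$. Hence $Q\rho(f_1(h))=Q$ and $Q\rho(\chi_0(m))=Q\pi(m)$. By (\ref{chart}),
\begin{equation}\label{Qa}
Q\rho(a)\approx Q\pi(a_G)\approx\rho(a)Q .
\end{equation}
It also follows that $QWQ$ almost commutes with the unit ball of $\pi(G)$. So it is close to its average over the unitary group of $G$. This average almost commutes with $QT$, and both lie in the ultraproduct of the relative commutants of $G$ in the corners $Q_jF_jQ_j$. Theorem \ref{lin} yields coordinatewise commuting self-adjoint elements $T'\approx QT$ and $W'\approx QWQ$ of that ultraproduct.

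Let $P\le Q$ be the spectral projection of $T'$ for $[\gamma,\infty)$. It commutes with $W'$ and $\pi(G)$, and
\begin{equation}\label{PT}
\|(1-P)T\|\le\gamma+o(1).
\end{equation}
If $f_2$ is continuous, zero on $(-\infty,\gamma/2]$ and one on $[\gamma,\infty)$, then $P\approx f_2(T)P$. Thus $(1-Q)WP\approx(1-Q)f_2(T)WP=0$, and so $PW\approx WP$. By (\ref{Qa}) we also have $P\rho(a)\approx\rho(a)P$.

Let $P'\le1-P$ be the spectral projection of $(1-P)W(1-P)$ for $[\sqrt\gamma,\infty)$. Since $\psi(\zeta a)=W\rho(a)\approx\rho(a)W$, this element is within $2\sqrt\gamma+o(1)$ of $PWP\rho(a)+P'\psi(\zeta a)P'$. Put $d=y+\varphi(PWP)$. As $P\in\bF T$, formula (\ref{module}) shows that
\begin{equation}\label{split}
\|ya+v\zeta a-da-\varphi(P'\psi(\zeta a)P')\|\le2\sqrt\gamma+o(1).
\end{equation}

Next we check that $d$ is almost orthogonal to $\varphi(P')$. Clearly $\varphi(P')\varphi(PWP)=0$. There is $V=VP'\in\bF$ with $\|V\|\le\gamma^{-1/2}$ and $P'\approx VW$. Since $\zeta y\approx f(h)\zeta y$, we have $W\rho(y)\approx T\rho(\zeta y)$. So (\ref{module}) and (\ref{PT}) give
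\[
\|\varphi(P')y\|\le\|VT\|+o(1)\le\sqrt\gamma+o(1).
\]

Finally, (\ref{module}) gives $\varphi(PWP)f_1(h)=\varphi(PWP)$ and
\[
\varphi(PWP)\chi_0(m)=\varphi(PWP\pi(m))\approx\varphi(\pi(m)PWP)=\chi_0(m)\varphi(PWP).
\]
Hence $d\approx f_1(h)df_1(h)$, and $d$ almost commutes with $\chi_0(m)$. On $\her(f_1(h))$ the map $\chi_0$ acts as a unital $*$-homomorphism. Averaging once more, we get a positive $d'\approx d$ in $\her(f_1(h))$ which commutes with $\chi_0(G)$. Then $m\mapsto\chi_0(m)d'$ is an order zero map of norm at most $2$, and $da\approx\chi_0(a_G)d'$ by (\ref{chart}). Lift half of this map, and apply Lemma \ref{almost} coordinatewise to it and to $\varphi|_{P'\bF P'}$. In view of (\ref{split}), the assertion follows if first $\gamma$ and then $\eta$ is small enough.
\end{proof}

\bn\label{absorb}
The following lemma will be used to close a cut in a colour.

\smallskip\noindent
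\begin{stmt}{Lemma}
Let $e,\ell$ be commuting positive contractions in a unital $C^*$-algebra $D$. Suppose that $x_0,\dots,x_K\in D$ satisfy
\[
\ell x_j=x_j,\qquad ex_j=\tfrac jK\,x_j,\qquad x_j^*x_j(1-\ell)=1-\ell .
\]
Then there is a unitary $u\in D$, homotopic to $1$, with $\|ueu^*-\ell e\|\le4/K$.
\end{stmt}
\begin{proof}
For $\alpha\in[0,1]$ let $\Delta(\alpha)=\mathrm{diag}(\alpha,0,\frac1K,\dots,1)\in M_{K+2}$. After sorting its entries, $\Delta(\alpha)$ is within $1/K$ of $\Delta(0)$. The sorting permutation changes only at the points $j/K$, by a transposition of two equal entries. Near each such point, replace the jump by a path of unitaries in the corresponding $2\times2$ block. We obtain a continuous unitary path $U$ with $\|U(\alpha)\Delta(\alpha)U(\alpha)^*-\Delta(0)\|\le2/K$. Then $V(\alpha,\alpha')=U(\alpha')^*U(\alpha)$ satisfies
\[
V(\alpha,\alpha)=1,\qquad\|V(\alpha,\alpha')\Delta(\alpha)-\Delta(\alpha')V(\alpha,\alpha')\|\le4/K .
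\]
Let $I$ be the ideal of $C^*(1,e,\ell)$ generated by $1-\ell$. We have $Ix_j=0$, and $x_i^*x_j=0$ for $i\ne j$. So, with $x_{-1}=1$, the formula $\Phi((f_{ij}))=\sum_{i,j=-1}^Kx_if_{ij}x_j^*$ defines a $*$-homomorphism $M_{K+2}(I)\to D$. It satisfies
\[
e\Phi(m)=\Phi(\Delta(e)m),\quad \ell e\,\Phi(m)=\Phi(\Delta(\ell e)m),\quad e-\ell e=\Phi(\Delta(e)-\Delta(\ell e)).
\]
The matrix $V(e,\ell e)-1$ has entries in $I$, so $u=1+\Phi(V(e,\ell e)-1)$ is a unitary, and
\[
ue-\ell e\,u=\Phi\big(V(e,\ell e)\Delta(e)-\Delta(\ell e)V(e,\ell e)\big)
\]
has norm at most $4/K$. Moving the second argument of $V$ linearly from $\ell e$ to $e$ connects $u$ to $1$.
\end{proof}

\bn\label{strand}
The elements $x_j$ will come from charts which are small, but large enough to dominate the whole algebra. If $x=(x_l)$ is a finite column, we write $ax=(ax_l)$ and $x^*ax=\sum x_l^*ax_l$, and we use the column norm.

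\smallskip\noindent
\begin{stmt}{Lemma}
Let $D$ be simple, separable, nuclear and quasidiagonal, $\Fh\subset D$ a finite set of contractions and $\eta>0$. There are an $\eta$-chart $\chi$ for $\Fh$ and a finite column $x$ over $D$ with $\|x\|\le1$ and
\[
\|x-\chi(1)x\|\le\eta,\qquad\|ax-xa\|\le\eta,\qquad\|a-x^*xa\|\le\eta\qquad(a\in\Fh).
\]
\end{stmt}
\begin{proof}
We may assume $\Fh=\Fh^*$. Put $\Fh'=\Fh\cup\Fh^2$ and let $\gamma>0$ be small. Let $\pi$ be an irreducible representation of $D$. There are finite rank projections $e$, increasing to $1$, which asymptotically commute with $\pi(D)$. This is clear if $D$ is elementary; otherwise $\pi$ is faithful and essential, and \cite{Vo} applies.

Every c.p.c.\ map from $D$ to a matrix algebra is a pointwise limit of c.p.c.\ maps which are normal with respect to $\pi$. So by nuclearity, for a suitable $e$ and $G=B(eH_\pi)$, $a_G=e\pi(a)e$, there is a c.p.c.\ map $\beta:G\to D$ with
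\[
\|\beta(a_G)-a\|<\gamma\qquad\text{and}\qquad\|[e,\pi(a)]\|<\gamma\qquad(a\in\Fh').
\]
By Kadison's transitivity theorem and \ref{oz}, there is a c.p.c.\ order zero map $\chi_0:G\to D$ with $\pi(\chi_0(m))e=m=e\pi(\chi_0(m))$. Let $e_{ij}$ be matrix units of $G$, and $u_{ij}$ their images under the supporting homomorphism of $\chi_0$. The elements $b_a=a-\chi_0(a_G)$ satisfy $\|\pi(b_a)e\|<\gamma$.

Let $\phi$ be the pure state of $D$ given by the range of $e_{11}$. By excision (\cite{AAP}, Proposition 2.2) there is a positive $d\in\her(\chi_0(e_{11}))$ of norm one such that $dcd-\phi(c)d^2$ is as small as we like for finitely many given $c\in D^+$. We apply this to $(1-\chi_0(e_{11}))^2$ and to the elements $\chi_0(e_{1i})b_a^*b_a\chi_0(e_{j1})$. Define a c.p.c.\ order zero map by $\chi(e_{ij})=u_{i1}du_{1j}$. Then $\|\chi_0(a_G)\chi(1)-\chi(a_G)\|<\gamma$ and $\|b_a\chi(1)\|<\gamma$. Hence $\chi$ is a $2\gamma$-chart for $\Fh'$.

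The matrix $(\beta(e_{ij}))$ is positive, so $\beta(e_{ij})=\sum_ly_{il}^*y_{jl}$ with $y_{jl}\in D$. Since $D$ is simple, there is a column $(c_k)$ of norm at most one, with entries in $\overline{(d-1+\gamma)_+D}$, such that $\sum c_k^*c_k$ is almost a unit for the $y_{jl}$. Let $x$ have the entries $\sum_ju_{j1}c_ky_{jl}$, indexed by $(k,l)$. Then $x^*x\le\beta(1)\le1$ and $\|x-\chi(1)x\|\le\gamma$, and we may assume $\|x^*\chi(\,\cdot\,)x-\beta\|\le2\gamma$. Therefore $\|x^*ax-a\|\le6\gamma$ for $a\in\Fh'$. For $a\in\Fh$, it follows that
\[
(ax-xa)^*(ax-xa)+a^*(1-x^*x)a=x^*a^*ax-a^*x^*ax-x^*a^*xa+a^*a
\]
has norm at most $18\gamma$. Both summands on the left are positive, so the lemma follows.
\end{proof}

\section{\large\sc The induction}

\bn\label{condZ}
Let $A$ be separable with Hausdorff primitive ideal space $X$. We say that $A$ satisfies {\em condition} (Z) if $A$ is nuclear and $A_Y$ is $\Zh$-stable for every closed set $Y\subset X$ disjoint from $\Xe$. This condition passes to quotients. By Theorem \ref{oai}, it holds whenever $\dn A<\infty$.

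\bn\label{main}
The next result contains both of our theorems. The extra factor $C_0(\R^d)$ is needed for the induction.

\smallskip\noindent
\begin{stmt}{Proposition}
Let $n\ge1$ and $d\ge0$. Let $A$ satisfy {\rm(Z)}, with $\Xe=\emptyset$ or $\dim\Xe+d\le n$, and put $B=A\otimes C_0(\R^d)$. Let $J$ be an ideal of a $C^*$-algebra $M$ with $\dn J\le n$, and let $q:M_\omega\to(M/J)_\omega$ be the quotient map. Assume that $J=0$ or that all fibres of $A$ are quasidiagonal.\\
If $\theta:B\to(M/J)_\omega$ is a $*$-homomorphism and $S\subset M_\omega$ is a separable $C^*$-subalgebra with $q(S)\subset\theta(B)$, then $S$ has an $n$-colouring.
\end{stmt}
\begin{proof}
We use induction on $\dim\Xe\ge-1$. The initial case runs along with the general one; the hypothesis enters only in Step 5.

The order of the choices matters, so we outline it first. In Step 2 we fix finitely many charts as in Lemma \ref{strand}. In Step 3 we colour a neighbourhood $O$ of $\Xe$. In Step 4 we use $\Zh$-stability over $C=X\setminus O$ to make a cut which is thin compared with the charts of Step 2. These data extend to a neighbourhood $N$ of $C$. Only then, in Step 5, do we choose a separating set $H\subset N\cap O$ and colour the cylinder over it, together with everything that lies in the ideal. Step 6 puts the pieces together.

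\step{Step 1: Reduction.}
Enlarging $S$, we may assume $q(S)=\theta(B)$. It suffices to find, for each $K\ge1$, positive contractions $e_i,\ell\in F(S)$, colours $e_i^\pm$ and elements $x_{ij}\in F(S)$, for $0\le i\le n$ and $0\le j\le K$, such that
\begin{gather}
\textstyle\sum_ie_i=1,\qquad\ell e_i=e_i^++e_i^-,\qquad e_i^+e_i^-=0,\label{R1}\\
\ell x_{ij}=x_{ij},\qquad e_ix_{ij}=\tfrac jK\,x_{ij},\qquad x_{ij}^*x_{ij}(1-\ell)=1-\ell .\label{R2}
\end{gather}
Indeed, $\ell e_i$ is then a colour by \ref{basic}(iii), and in particular $\ell$ commutes with $e_i$. By Lemma \ref{absorb} and \ref{rem}(iii), $e_i$ is within $4/K$ of a colour, and \ref{rem}(ii) applies.

Fix $K$, $0<\varepsilon<1$ and a finite set $\Fh\subset S$ of contractions. By density we may assume that $q(a)=\theta(b_a)$ for $a\in\Fh$, where $b_a\in B$ is a contraction supported in a compact set $L\subset X\times\R^d$.

By the $\varepsilon$-test it is enough to produce the elements above in $(M^+)_\omega$, of norm at most $3$ and positive except for the $x_{ij}$, with the following properties. Up to a universal multiple of $\varepsilon$, they commute with $\Fh$, they satisfy (\ref{R1}) and (\ref{R2}) after multiplication by $a\in\Fh$ from the right, and the sets $e_i^\pm\Fh$ are monochrome.

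Choose $0<\eta\le\varepsilon$ such that $20\eta$ is admissible for $\varepsilon$ in Lemma \ref{merge}.

\step{Step 2: Charts at quasidiagonal fibres.}
Put $L_0=L$ if all fibres of $A$ are quasidiagonal, and $L_0=L\cap(\overline{\Xe}\times\R^d)$ otherwise. By \ref{field}(ii), Lemma \ref{strand} applies to the fibre of $B$ at each point of $L_0$. We use it with $\eta/2$ and lift the chart and the column to $B$. The estimates then hold with $\eta$ on a neighbourhood of the point.

Cover $L_0$ by finitely many of these neighbourhoods, indexed by $\alpha$. Choose positive functions $\rho_\alpha$ with compact support in them, such that $\rho=\sum\rho_\alpha$ is at most one, and equal to one near $L_0$. Multiply the $\alpha$-th column by $\rho_\alpha^{1/2}$. Multiply the $\alpha$-th chart by a cutoff function which is supported in the neighbourhood and is one on the support of $\rho_\alpha$, and call the result $\chi^0_\alpha$. Set $p_\alpha=(2\chi^0_\alpha(1)-1)_+$ and $\chi_\alpha=\min(1,2\chi_\alpha^0)$.

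Then $\chi_\alpha:G_\alpha\to B$ is a $2\eta$-chart for the $b_a$. The element $p_\alpha$ commutes with its range, $\chi_\alpha(1)p_\alpha=p_\alpha$ and $\|[p_\alpha,b_a]\|\le2\eta$. The columns combine to a single column $x=(x_{\alpha l})$, $1\le l\le\nu$, with $\|x\|\le1$ and
\begin{equation}\label{col}
\|((1-p_\alpha)x_{\alpha l})\|\le2\eta,\qquad\|b_ax-xb_a\|\le\eta,\qquad\|(x^*x-\rho)b_a\|\le\eta .
\end{equation}
The elements $(1-\rho)b_a$ are zero if all fibres are quasidiagonal. In any case, since $L$ is compact, they vanish over some open set $O_0\supset\Xe$ of $X$.

\step{Step 3: The elementary fibres.}
In an elementary fibre, the $b_a$ are almost contained in a finite-dimensional subalgebra, which lifts to a closed neighbourhood. So Proposition \ref{top}(ii) provides families $\Vh_0,\dots,\Vh_n$, each consisting of disjoint open subsets of $X\times\R^d$, which cover $\Xe\times\R^d$ and have the following property. For each member $V$ there is a $*$-homomorphism $\iota_V:G_V\to B_{\overline V}$, with $G_V$ finite-dimensional, such that each $b_a$ is within $\eta$ of the image of the unit ball of $G_V$.

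Let $O$ be the set of those points of $O_0$ over which $L$ is covered by these families. It is open and contains $\Xe$. (If $\Xe=\emptyset$, take empty families and $O=\emptyset$.) Put $C=X\setminus O$. By (Z), the algebra $B_C=A_C\otimes C_0(\R^d)$ is $\Zh$-stable.

\step{Step 4: A model over $C$.}
Let
\[
D=C([0,1])\otimes B_C\otimes\Zh\otimes\Zh\otimes\Zh ,
\]
with $\tau$ the coordinate of $[0,1]$, and let $D_0$ be the ideal of elements vanishing at $\tau=0$. Elements of $B$ and of the other tensor factors are regarded as multipliers of $D$.

In the first copy of $\Zh$ choose nonzero positive contractions with $z_\alpha z_\alpha'=z_\alpha'$ and $z_\alpha'z_\alpha''=z_\alpha''$, the $z_\alpha$ being pairwise orthogonal.

In the second copy choose commuting positive contractions $h_0,\dots,h_n$ with sum $1$, and nonzero positive contractions $o_{ij}$, such that $h_io_{ij}=\frac jK\,o_{ij}$. This can be done inside $C([0,1])\subset\Zh$, by means of a path in the $n$-simplex which pauses at suitable points. Here we use $n\ge1$.

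In the third copy take $\xi$ as in \ref{Z}(i). Choose $0<\gamma<1$ with
\[
3\gamma\nu<(1-\gamma)\,\mathrm d(z_\alpha'')\,\mathrm d(o_{ij})\qquad\text{for all }\alpha,i,j.
\]
Let $\vartheta:[0,1]\to[0,1+\gamma]$ be continuous, zero on $[0,\frac13]$ and equal to $1+\gamma$ on $[\frac23,1]$. Put
\begin{gather*}
s(\tau)=\min\big(1,\gamma^{-1}(\vartheta(\tau)-\xi)_+\big),\\
\ell_-=(1-3s)_+,\qquad\ell_+=(3s-2)_+,\qquad\ell_0=\ell_-+\ell_+,\qquad\sigma=\min(1,(3s-1)_+).
\end{gather*}
Thus $s=0$ for $\tau\le\frac13$ and $s=1$ for $\tau\ge\frac23$. Also $\sigma\ell_-=0$ and $\sigma\ell_+=\ell_+$.

The cut $1-\ell_0$ is supported where $\xi\in[\vartheta-\gamma,\vartheta]$. Let $\Omega$ be the piecewise linear function of $\xi$ which is one on this interval and zero at distance $\gamma$ or more from it. Let $\Omega^\perp$ be the minimum of $1$ and the distance from $\xi$ to the interval. Then $\mathrm d(\Omega(\tau))\le3\gamma$ and $\mathrm d(\Omega^\perp(\tau))\ge1-\gamma$. Apply \ref{Z}(ii) to $\Omega$ and $z_\alpha''o_{ij}\Omega^\perp$. We get elements $u_{ij\alpha l}\in C([0,1],\Zh^{\otimes3})$ which are fixed under left multiplication by $z_\alpha'$ and by $\ell_0$, and satisfy
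\[
h_iu_{ij\alpha l}=\tfrac jK\,u_{ij\alpha l},\qquad u_{ij\alpha l}^*u_{ij\alpha'l'}=\delta_{\alpha\alpha'}\delta_{ll'}(2\Omega-1)_+ .
\]

Choose continuous functions $\kappa_0,\kappa,\kappa_1:[0,1]\to[0,1]$ as follows: $\kappa_0(\tau)=\min(1,8\tau)$, the function $\kappa$ vanishes outside $[\frac18,\frac78]$, $\kappa\kappa_1=\kappa_1$, and $\kappa_1=1$ on $[\frac13,\frac23]$. Define
\[
\chi=\kappa_0\sum_\alpha\chi_\alpha\otimes z_\alpha,\qquad p=\kappa\sum_\alpha p_\alpha\otimes z_\alpha',\qquad x_{ij}'=\kappa_1\sum_{\alpha,l}x_{\alpha l}\otimes u_{ij\alpha l}.
\]
Then $\chi:\bigoplus G_\alpha\to D_0$ is a $2\eta$-chart for the $b_a$, $\chi(1)p=p$ and $\|[p,b_a]\|\le2\eta$. The multipliers $p$, $s$ and $h_i$ commute with each other and with the range of $\chi$. The $x_{ij}'$ are contractions, and by (\ref{col})
\begin{equation}\label{xrel}
\begin{gathered}
\ell_0x_{ij}'=x_{ij}',\qquad h_ix_{ij}'=\tfrac jK\,x_{ij}',\qquad\|(1-p)x_{ij}'\|\le2\eta,\\
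\|[x_{ij}',b_a]\|\le\eta,\qquad\|((x_{ij}')^*x_{ij}'-\rho)(1-\ell_0)b_a\|\le\eta .
\end{gathered}
\end{equation}

By \ref{oai} and \ref{basic}(i), $D\subset D_\omega$ has an $n$-colouring. Apply Lemma \ref{merge} to its $i$-th colour and the chart $\chi$, with $y=\ell_+ph_i$ and $\zeta=\ell_+(1-p)$. Then pass to a suitable coordinate of the ultrapower. We obtain positive contractions $w_i\in D^+$ and isometric order zero maps $\varphi_i$ from finite-dimensional algebras to $D$, such that each $(\ell_+ph_i+w_i\ell_+(1-p))b_a$ is within $2\varepsilon$ of the range of $\varphi_i$. Moreover, when tested against finitely many given elements of $D$, the $w_i$ add up to $1$ and commute with finitely many given multipliers, as precisely as we like. They also commute with the $b_a$ as precisely as we like.

Define positive contractions in $\Mh(D)$ by
\begin{align*}
m_1&=1-(1-\sigma)(1-p), & d_i&=ph_i+(\sigma(1-p))^{1/2}\,w_i\,(\sigma(1-p))^{1/2},\\
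m_2&=1-\ell_-(1-p), & c_i&=\ell_+^{1/2}d_i\ell_+^{1/2},\qquad\quad y_i=\ell_-ph_i .
\end{align*}
Like $1-\ell_0$ and $x_{ij}'$, they vanish for $\tau\le\frac18$. We have $m_1=1$ for $\tau\ge\frac23$, and
\begin{equation}\label{ident}
\begin{gathered}
\ell_0(1-m_1)=1-m_2,\qquad c_i(1-m_2)=c_iy_i=0,\\
\textstyle\|(\sum_id_i-m_1)b_a\|\le\eta,\qquad\|(\ell_0d_i-y_i-c_i)b_a\|\le\eta .
\end{gathered}
\end{equation}
Each $c_ib_a$ is within $3\varepsilon$ of $\kappa_0\varphi_i(m)$ for some $m$ of norm at most $4$.

\step{Step 5: The separating set.}
By \ref{Z}(iii), choose $\beta:B_C\otimes\Zh^{\otimes3}\to B_C$ which almost fixes the $b_a$ and the $\rho b_a$. Let $\mu:B_C\to B$ be a c.p.c.\ lift, and put
\[
\Lambda_0=\id\otimes\mu\beta:D_0\to C_0((0,1])\otimes B .
\]
Lift the compositions of $\id\otimes\beta$ with $\chi$ and with $\kappa_0\varphi_i$ to c.p.c.\ order zero maps into $C_0((0,1])\otimes B$. Let $r\in D$ be a positive contraction which is almost a unit for the finitely many elements of $D$ occurring in Step 6; all of these are determined by now.

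The norm in $B_C$ is the infimum of the norms over closed neighbourhoods of $C$. So there is a closed neighbourhood $N$ of $C$ over which the following hold, as precisely as we like: $\Lambda_0$ is multiplicative on any given finite set, $\mu\beta$ fixes the $b_a$ and the $\rho b_a$, and $\Lambda_0\chi$ and $\Lambda_0(\kappa_0\varphi_i)$ agree with the order zero lifts.

By \ref{top}(i) there are disjoint open sets $U_+\supset C$ and $U_-\supset X\setminus\mathrm{int}\,N$ such that $H=X\setminus(U_+\cup U_-)$ satisfies $\dim(H\cap\Xe)<\dim\Xe$. If $\Xe=\emptyset$, we take instead $U_+=X$ and $H=U_-=\emptyset$. In both cases
\[
U_+\cup H\subset N\qquad\text{and}\qquad U_-\cup H\subset O.
\]

Let $B_\pm=C_0(U_\pm)B$, and consider the ideals $S_\pm=S\cap q^{-1}(\theta(B_\pm))$ and $S_0=S\cap J_\omega$ of $S$. Note that $S_+S_-\subset S_0\subset S_\pm$. There are orthogonal positive contractions $t_\pm\in M_\omega\cap S'$ with
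\[
t_\pm S_\mp=0\qquad\text{and}\qquad(1-t_\pm)S_\pm\subset J_\omega .
\]
To see this, take $k_\pm$ from approximate units of $S_\pm$, and then $k_0$ from one of $S_0$, all quasicentral in $S$. The elements $(1-k_0)^{1/2}k_\pm(1-k_0)^{1/2}$ satisfy the conditions approximately, and the $\varepsilon$-test applies.

We obtain $*$-homomorphisms with orthogonal ranges,
\[
\Theta_\pm:C_0((0,1])\otimes B\to M_\omega,\qquad\Theta_\pm(f\otimes b)=f(t_\pm)a\quad\text{if }a\in S,\ q(a)=\theta(b).
\]
The map $\Theta_\pm$ factors through restriction to $U_\pm\cup H$.

Put $t=t_+-t_-$. Let $S_1$ be the closed span of the $f(t)a$ with $f\in C([-1,1])$ and $a\in S$. Let $S_2\subset S_1$ be the ideal spanned by those with $f(\pm1)=0$. The $*$-homomorphism $f\otimes b\mapsto f(q(t))\theta(b)$ on $C_0((-1,1))\otimes B$ vanishes for $b\in B_++B_-$. Hence
\[
q(S_2)\ \text{ is a homomorphic image of }\ A_H\otimes C_0(\R^{d+1}).
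\]
So $S_2$ has an $n$-colouring. If $H=\emptyset$ this is \ref{basic}(i), and otherwise it is the induction hypothesis for $A_H$.

Lift the colours to positive contractions $\bar v_i$. Choose $g\in C_0((-1,1))$ with $0\le g\le1$ and $g=1$ on $[-\frac13,\frac23]$, and put $v_i=g(t)^{1/2}\bar v_ig(t)^{1/2}$. For $a\in S_1$ we have $v_ia=\bar v_ig(t)a=av_i$. Thus the $v_i$ are colours for $S_1$, and $\sum v_ia=g(t)a$.

Finally put $\Lambda=\Theta_+\Lambda_0:D_0\to S_1$. For each multiplier $m$ among $m_1$, $m_2$, $d_i$, $c_i$, $y_i$, $1-\ell_0$ and $x'_{ij}$, put $\widetilde m=\Lambda(r^{1/2}mr^{1/2})$. By the choice of $\beta$, $r$ and $N$, we have
\begin{equation}\label{transport}
\begin{gathered}
\widetilde m\Lambda(z)\approx\Lambda(mz),\qquad\widetilde ma\approx\Lambda(mb_a),\\
\Lambda(z)a\approx\Lambda(zb_a),\qquad\Lambda(fb_a)\approx f(t_+)a
\end{gathered}
\end{equation}
for $a\in\Fh$ and the finitely many $z\in D_0$ and $f\in C_0((0,1])$ used below. The same holds with the factors reversed, and all errors are at most $\eta$. Also, $\Lambda\chi$ and $\Lambda(\kappa_0\varphi_i)$ are within $\eta$ of c.p.c.\ order zero maps $\widetilde\chi$ and $\widetilde\varphi_i$ into the range of $\Theta_+$.

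We claim that, in addition,
\begin{equation}\label{rho}
\Lambda\big((1-\ell_0)(1-\rho)b_a\big)\approx0 .
\end{equation}
If all fibres are quasidiagonal, the left side is zero. Otherwise $J=0$. Then $\Theta_+(\kappa\otimes(1-\rho)b_a)=0$, because $\kappa(1)=0$ and $(1-\rho)b_a$ vanishes over $H\subset O_0$. As $1-\ell_0=(1-\ell_0)\kappa$, the claim follows.

\step{Step 6: The colours.}
The part of $L$ over $U_-\cup H$ is compact and covered by the families $\Vh_i$. Choose finitely many positive functions $f_V\in C_c(V)$, indexed by members of these families, whose sum is at most one, and equal to one on that set. Choose $f_V'\in C_c(V)$ with $0\le f_V'\le1$ and $f_V'f_V=f_V$. With $\lambda(\tau)=1-g(-\tau)$ and $\lambda'(\tau)=\min(1,3\tau)$, set
\[
R_i=\Theta_-\Big(\lambda\otimes\sum_{V\in\Vh_i}f_V\iota_V(1)\Big),\qquad\chi_i^-=\Theta_-\Big(\lambda'\otimes\sum_{V\in\Vh_i}f_V'\iota_V(\,\cdot\,)\Big).
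\]
The members of $\Vh_i$ are disjoint, so $\chi_i^-:\bigoplus G_V\to S_1$ is a $2\eta$-chart for $\Fh$. The element $R_i$ commutes with its range, $\chi_i^-(1)R_i=R_i$, and
\[
\textstyle\|[R_i,a]\|\le2\eta,\qquad\|\sum_iR_ia-\lambda(t_-)a\|\le2\eta .
\]
Now define
\begin{gather*}
e_i=R_i+v_i(1-\widetilde m_1)+\widetilde d_i,\qquad\ell=1-\widetilde{(1-\ell_0)},\qquad x_{ij}=\widetilde{x_{ij}'},\\
e_i^-=R_i+v_i(1-\widetilde m_2)+\widetilde y_i,\qquad e_i^+=\widetilde c_i .
\end{gather*}
We verify the requirements of Step 1. From here on, $\approx$ allows a universal multiple of $\eta$. Recall that $v_i$ commutes with $S_1$, and that $R_i$ is orthogonal to all the $\widetilde m$. By (\ref{transport}), the elements just defined almost commute with $\Fh$.

By (\ref{ident}) and (\ref{transport}),
\[
\textstyle\sum_ie_ia\approx\lambda(t_-)a+g(t)a+(1-g)(t_+)\,\widetilde m_1a\approx a,
\]
because $m_1=1$ at all $\tau\in[0,1]$ with $g(\tau)\ne1$. In the same way,
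\[
\ell e_ia\approx R_ia+v_i(1-\widetilde m_2)a+\widetilde y_ia+\widetilde c_ia=(e_i^-+e_i^+)a\qquad\text{and}\qquad e_i^+e_i^-a\approx0 .
\]
This is (\ref{R1}).

By (\ref{xrel}) we have $(1-m_1)x_{ij}'\approx0$ and $d_ix_{ij}'\approx\frac jK\,x_{ij}'$. Hence $\ell x_{ij}a\approx x_{ij}a$ and $e_ix_{ij}a\approx\frac jK\,x_{ij}a$. By (\ref{xrel}) and (\ref{rho}),
\[
x_{ij}^*x_{ij}(1-\ell)a\approx\Lambda((1-\ell_0)\rho b_a)\approx(1-\ell)a .
\]
This is (\ref{R2}).

The elements $e_i^+a\approx\Lambda(c_ib_a)$ are within a universal multiple of $\varepsilon$ of the range of $\widetilde\varphi_i$. For $e_i^-$ we apply Lemma \ref{merge} in $S_1$, to the colour $v_i$ and the chart $\chi_i^-\oplus\widetilde\chi$, with
\[
y=R_i+\widetilde y_i\qquad\text{and}\qquad\zeta=1-\widetilde m_2 .
\]
In $D$, the multipliers $y_i$ and $m_2$ commute with the range of $\chi$, and we have $\chi(1)y_i=y_i$ and $\|[m_2,b_a]\|\le2\eta$. So by (\ref{transport}) the hypotheses of the lemma hold with $20\eta$. Therefore $e_i^-\Fh$ is $\varepsilon$-monochrome, which completes the proof.
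\end{proof}

\section{\large\sc The value of the nuclear dimension}

\bn\label{thmA}
\begin{stmt}{Theorem}
Let $A$ be a separable $C^*$-algebra with Hausdorff primitive ideal space $X$. Then $\dn A<\infty$ if and only if $A$ satisfies {\rm(Z)} and $\dim\Xe<\infty$. In this case either $A$ is $AF$, or
\[
\dn A=\max(1,\dim\Xe)=\max(1,\delta(A)).
\]
\end{stmt}
\begin{proof}
The two conditions are necessary by \ref{condZ} and \ref{field}(i). The lower bound follows from \ref{field}(i) and \ref{perm}. For the upper bound apply Proposition \ref{main} with $n=\max(1,\dim\Xe)$, $d=0$, $J=0$, $S=M=A$ and $\theta$ the diagonal embedding. Then use \ref{basic}(ii).
\end{proof}

\bn
{\bf Example:} Let $X$ be the Hilbert cube and $n\ge1$. Let $K_1\subset K_2\subset\cdots$ be closed $n$-dimensional subsets with dense union, and
\[
A=\{f\in C(X,M_{2^\infty})\mid f(K_j)\subset M_{2^j}\text{ for all }j\}.
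\]
Here $\Xe=\bigcup K_j$, and $A_Y=C(Y,M_{2^\infty})$ for closed sets $Y$ disjoint from $\Xe$. So $\dn A=n$. The base space is infinite-dimensional, and no nonzero ideal of $A$ is of type I or $\Zh$-stable.

\bn
By a composition series we mean an increasing family of ideals $I_\alpha$, indexed by ordinals, which runs from $0$ to the whole algebra and is continuous at limit ordinals.

\smallskip\noindent
\begin{stmt}{Definition}
A separable $C^*$-algebra is layered if it has a composition series such that each $I_{\alpha+1}/I_\alpha$ has Hausdorff primitive ideal space and quasidiagonal fibres.
\end{stmt}

The class contains all separable continuous fields of simple quasidiagonal algebras and all separable algebras of type I, and it is closed under extensions. A layered algebra need not be quasidiagonal, or even finite.

\bn\label{thmB}
\begin{stmt}{Theorem}
Let $I$ be an ideal in a separable $C^*$-algebra $E$, and suppose that $E/I$ is layered. Then
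\[
\dn E=\max(\dn I,\ \dn E/I).
\]
\end{stmt}
\begin{proof}
Let $n$ be the right hand side. By \ref{perm} we only have to show $\dn E\le n$, for finite $n$. Then $E$ is nuclear. If $n=0$, then $E$ is an extension of $AF$ algebras and hence $AF$ \cite{Br}. So let $n\ge1$.

Suppose first that $A=E/I$ has Hausdorff primitive ideal space and quasidiagonal fibres. It satisfies (Z), and $\dim\Xe\le n$. Apply Proposition \ref{main} with $d=0$, $J=I$, $S=M=E$ and $\theta$ the diagonal embedding. Then \ref{basic}(ii) gives $\dn E\le n$.

In general, let $E_\alpha\subset E$ be the preimages of a composition series of $E/I$ as in the definition. Its layers have nuclear dimension at most $n$. By transfinite induction $\dn E_\alpha\le n$ for all $\alpha$: at successors use the case just treated, and at limits use \ref{perm}.
\end{proof}

\bn\label{corC}
\begin{stmt}{Corollary}
Let $A$ be a separable $C^*$-algebra with an ideal $I$, possibly zero, such that $I$ has Hausdorff primitive ideal space and $A/I$ is layered. Then $\dn A$ is $0$, $\max(1,\delta(A))$ or $\infty$. In particular it is $0$, $1$ or $\infty$ if $\delta(A)\le1$.
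\end{stmt}
\begin{proof}
Suppose $0<\dn A<\infty$, and put $n=\max(1,\delta(A))\le\dn A$. The invariant $\delta$ does not increase when passing to ideals or quotients. So by Theorem \ref{thmA}, the ideal $I$ and all layers of $A/I$ have nuclear dimension at most $n$. The transfinite induction in \ref{thmB} now shows $\dn A\le n$.
\end{proof}

\bn
\begin{stmt}{Corollary}
Let $A$ and $B$ be nonzero separable $C^*$-algebras. If both have Hausdorff primitive ideal space, or if both are layered, then
\[
\dn(A\otimes B)\le\dn A+\dn B .
\]
\end{stmt}
\begin{proof}
By \ref{perm} we may assume that both terms on the right are finite and nonzero, and then the left side is finite. In the Hausdorff case, $A\otimes B$ has the primitive ideal space $X\times Y$, with fibres $A_x\otimes B_y$. Such a fibre is elementary exactly if both factors are. So Theorem \ref{thmA} and \ref{field}(i) give
\[
\dn(A\otimes B)\le\max(1,\dim(\Xe\times Y_{\mathrm{el}}))\le\dn A+\dn B.
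\]
In the layered case, $A\otimes B$ has a composition series whose layers are the tensor products of those of $A$ and $B$. Their fibres are quasidiagonal, so the first case and the transfinite induction in \ref{thmB} apply.
\end{proof}

\section{\large\sc Some open questions}

\bn
Does Theorem \ref{thmB} hold without quasidiagonality of the fibres, for instance if $E/I$ is a Kirchberg algebra and $I$ is arbitrary? We need the charts of Lemma \ref{strand} wherever a colour is cut. In Theorem \ref{thmA} the cut can be kept close to the elementary locus, where quasidiagonality is automatic. In an extension it runs along the whole quotient.

\bn
Does $(*)$ hold for every separable $C^*$-algebra of finite nuclear dimension which is not $AF$? Our induction needs separating closed sets in the primitive ideal space. It says nothing about an antiliminal primitive algebra with a separating family of finite-dimensional representations, since there no nonempty open set is Hausdorff.

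\bn
Is the decomposition rank of a continuous field of simple $C^*$-algebras, when finite, given by the same formula? The approximations constructed here do not keep the sum of the order zero maps contractive.

\end{document}
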